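# Non-tempered branching laws: all irreducible representations of $GL_n(\mathbb C)$ and all cohomological representations of $U(p,q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide when $\mathrm{Hom}_{GL_n(\mathbb C)}(\pi,\sigma)\neq0$ for arbitrary irreducible representations $\pi$ of $GL_{n+1}(\mathbb C)$ and $\sigma$ of $GL_n(\mathbb C)$. The criterion is a system of inequalities in a poset built from the Langlands parameters. We also extend He's branching law for $U(p,q)\supset U(p-1,q)$ from discrete series to all unitary representations with nonzero cohomology.

## 1. Introduction

All representations are Casselman–Wallach representations, and all maps are continuous. For the pairs $G\supset H$ considered here, $\dim\mathrm{Hom}_H(\pi,\sigma)\le1$ when $\pi$ and $\sigma$ are irreducible [SZ]. The branching problem asks when equality holds.

### Previous results

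For real unitary groups, He [He] solved the problem for discrete series, and pointed to the modules $A_{\mathfrak q}(\lambda)$ as the case relevant to Shimura varieties. The tempered case is due to Beuzart-Plessis [BP] and Xue [X]. For generic packets and standard modules see C. Chen [C].

Gan, Gross and Prasad [GGP] made conjectures for representations of Arthur type, but gave no precise prediction for whole Arthur packets. Chen, Chong and Wang [CCW] recently proved parts of these conjectures for $p$-adic classical groups. Over $\mathbb R$, Harris, Kobayashi and Speh [HKS, KS] proved stability under certain translations and a vanishing criterion, and treated some families of $A_{\mathfrak q}(\lambda)$.

For $p$-adic general linear groups, Chan settled the Arthur-type case [Ch1] and then the general case [Ch2], with a criterion in terms of derivatives; see also [P]. For Archimedean general linear groups the answer was known for generic representations [J] and for representations of Arthur type [CC, Bo]. To my knowledge, no criterion for arbitrary irreducible representations was known in unbounded real rank.

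### Complex general linear groups

A *point* is a pair $v=(x_v,y_v)\in\mathbb C^2$ with $x_v-y_v\in\mathbb Z$. It defines a character $\chi_v(z)=z^{x_v}\bar z^{y_v}$ of $\mathbb C^\times$. Irreducible representations of $GL_m(\mathbb C)$ correspond to multisets $V$ of $m$ points: $L(V)$ has Langlands parameter $\bigoplus_{v\in V}\chi_v$.

Given two multisets $V,W$, order $V\sqcup W$ by declaring $u<u'$ when both coordinates of $u'-u$ lie in

- $\{1,2,3,\dots\}$, if $u,u'$ belong to the same multiset;
- $\{\frac12,\frac32,\frac52,\dots\}$, if they belong to different multisets.

A subset $C$ is *convex* if $u<u'<u''$ and $u,u''\in C$ imply $u'\in C$. Write $V_C=V\cap C$ and $W_C=W\cap C$. The *width* $\mathrm{wd}$ of a poset is the largest size of an antichain.

**Theorem A.** *Let $|V|=n+1$ and $|W|=n$. Then $\mathrm{Hom}_{GL_n(\mathbb C)}(L(V),L(W))\ne0$ if and only if every convex $C\subset V\sqcup W$ satisfies*
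$$-\mathrm{wd}(W_C)\ \le\ |V_C|-|W_C|\ \le\ \mathrm{wd}(V_C).\tag{1}$$

There is no unitarity, regularity or integrality hypothesis. Generic representations correspond to antichains, for which (1) always holds. Finite-dimensional representations correspond to chains, for which (1) is Weyl's interlacing law.

### Unitary groups

Call an irreducible unitary representation of $U(p,q)$ *cohomological* if it has the infinitesimal character of a finite-dimensional representation. These are exactly the $A_{\mathfrak q}(\lambda)$ in the good range [VZ, SR].

Such a representation is presented by *blocks* $(I_i;p_i,q_i)$. The $I_i$ are disjoint segments of consecutive elements of $\mathbb Z+\frac{p+q-1}2$, and $p_i+q_i=|I_i|$. One induces cohomologically from the character of $\prod U(p_i,q_i)$ with infinitesimal character $(I_i)$, after the usual shift. A block is *compact* if $p_iq_i=0$. Splitting a compact block, or adding an empty one, does not change the representation.

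**Theorem B.** *Let $\pi,\sigma$ be cohomological representations of $U(p,q)$ and $U(p-1,q)$. Then $\mathrm{Hom}_{U(p-1,q)}(\pi,\sigma)\neq0$ if and only if they have presentations $(I_i;p_i,q_i)$ and $(J_i;p'_i,q'_i)$, $1\le i\le r$, such that:*

1. *the sets $I_i\cup J_i$ are intervals of $\frac12\mathbb Z$, listed in decreasing order;*
2. *$(p_i-p_i',\,q_i-q_i')$ is $(1,0)$ or $(0,-1)$ for odd $i$, and $(-1,0)$ or $(0,1)$ for even $i$.*

When all blocks have at most one element, these four differences are He's symbols $+,\ominus,\oplus,-$, and (2) is his interlacing relation. In general $I_i$ and $J_i$ are concentric and their lengths differ by one, so the associated Arthur parameters form a relevant pair. Theorem B therefore proves the "period implies relevance" assertion of [GGP, Conjecture 7.1] for cohomological representations. It also determines which members of two Adams–Johnson packets have a period.

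We do not treat $GL_n(\mathbb R)$ or the remaining representations of $U(p,q)$.

### Method

Two standard modules carry a unique invariant form, and we must decide whether it descends to their Langlands quotients. Translation functors move the points of the parameters. The number of points that can be moved across a region without killing the form is governed by a matching problem. A linear algebra argument shows that, under (1), no other composition factor is compatible with these matching numbers. Theorem B combines the same translation identity with the method of Mœglin and Waldspurger [MW].

## 2. Translating invariant forms

Let $(G,H)$ be $(GL_{n+1}(\mathbb C),GL_n(\mathbb C))$, or a pair of unitary groups in $n+1$ and $n$ variables. Let $\mathfrak g=\mathfrak{gl}_{n+1}\supset\mathfrak h=\mathfrak{gl}_n$ be the complexified Lie algebras in the second case, and their holomorphic summands in the first. Infinitesimal characters refer to $\mathfrak g$ and $\mathfrak h$. Write $E=E'\oplus\mathbb Ce$ for the standard representation, where $E'=\mathbb C^n$ and $e=e_{n+1}$.

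Let $M,N$ be representations of $G,H$ with infinitesimal characters $(\lambda_i)$, $(\nu_j)$. Let $\Phi(M,N)$ be the space of $H$-invariant bilinear forms on $M\times N$. Put
$$P(u)=\prod_i(u-\lambda_i),\qquad Q(u)=\prod_j(u+\nu_j+\tfrac12),\qquad P_a(u)=P(u)/(u-a).$$

The endomorphism $Y=\sum E_{ij}\otimes E_{ji}+\frac n2$ of $M\otimes E$ is an affine function of the Casimir operator, and $P(Y)=0$. Its generalized $a$-eigenspace $F_aM$ is the translation of $M$ that raises one entry $a$ to $a+1$. Define $Y_N$ on $N\otimes E'$, and $F_aN$, in the same way with shift $\frac{n-1}2$.

For $\ell\in\Phi(M,N)$ define $T\ell\in\Phi(M\otimes E,N)$ and $T'\ell\in\Phi(M,N\otimes E')$ by
$$T\ell(m\otimes\xi,m')=e^*(\xi)\,\ell(m,m'),\qquad T'\ell(m,m'\otimes e_i)=\ell(E_{i,n+1}m,m').$$
These operations make sense for all $M,N$ and are natural in both.

The following lemma extends the translation theorems of [HKS], where the centre is assumed to act semisimply.

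**Lemma 1.** *Let $a+a'=-\frac12$. Let $\alpha$ be the multiplicity of $a$ in $\lambda$, and $\beta$ that of $a'$ in $\nu$.*

1. *If $\alpha>\beta$ and $\ell\neq0$, then $T\ell$ is nonzero on $F_aM$. If also $\beta=0$, it is nonzero on the image of $P_a(Y)$.*
2. *If $\beta>\alpha$ and $\ell\ne0$, then $T'\ell$ is nonzero on $F_{a'}N$.*
3. *If $\Phi(M,N)=0$, then $\Phi(F_aM,N)\cong\Phi(M,F_{a'}N)$.*

*Proof.* We have $\Phi(M\otimes E,N)=\Phi(M,N\otimes E')\oplus\Phi(M,N)$. The transpose of $Y$ has block form $\begin{pmatrix}A&T'\\ C&D\end{pmatrix}$. Invariance under $\mathfrak h$, and the identity $\sum E_{ij}E_{ji}=n$ on $E'$, show that $A$ is the transpose of $-Y_N-\frac12$. This proves (3).

We claim that the lower right block of $(u-Y)^{-1}$ is the scalar $Q(u)/P(u)$. The corresponding block of $Y^k$ is the action of an element of $U(\mathfrak g)^{\mathfrak h}$. This algebra is generated by the centres of $U(\mathfrak g)$ and $U(\mathfrak h)$ [Kn]. So the block is a scalar depending polynomially on $(\lambda,\nu)$.

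It therefore suffices to check the claim for finite-dimensional $M$ and $N^\vee$ whose highest weights interlace with large gaps. By Weyl's law, the transpose of $Y$ and the block $A$ then have characteristic polynomials $P$ and $Q$. The claim follows from Cramer's rule.

If $\alpha>\beta$, then $Q/P$ has a pole at $a$. Moreover, the lower right block of $P_a(Y)$ is $Q(a)$. This proves (1). Finally, the Schur complement formula gives
$$u-D-C(u-A)^{-1}T'=P(u)/Q(u).$$
The right side has a pole at $a$ if $\beta>\alpha$, which proves (2). ∎

## 3. Standard modules of $GL_n(\mathbb C)$

Two points of $V\sqcup W$ are in the same *class* if their $x$-coordinates differ by an element of $\mathbb Z$ (same multiset) or $\frac12+\mathbb Z$ (different multisets). Points in different classes are incomparable, so (1) can be checked class by class.

Geometric language always refers to one class, translated so that its $V$-points lie in $\mathbb Z^2$ and its $W$-points in $(\frac12+\mathbb Z)^2$. "Right" means larger $x$, and "higher" means larger $y$. Points in the other classes stay fixed.

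We use three known facts. For the first two see [D, BG], and for the third see [J, §2] and [CPS].

**(S1)** Order $V$ so that $v$ precedes $v'$ whenever $v>v'$. The principal series $S(V)=\chi_{v_1}\times\chi_{v_2}\times\cdots$ does not depend on the order. It has a unique maximal submodule $\operatorname{rad}S(V)$, with quotient $L(V)$, and $L(V)^\vee=L(-V)$. If $V$ is an antichain, $S(V)$ is irreducible. If $V$ is a chain, $L(V)$ is finite-dimensional. The product $L(V')\times L(V'')$ has $L(V'\sqcup V'')$ as a composition factor.

**(S2)** If $L(V_1)$ is a composition factor of $\operatorname{rad}S(V)$, then $V_1$ arises from $V$ by one or more replacements of a pair $v<v'$ by $(x_v,y_{v'}),(x_{v'},y_v)$.

Write $V_1\preceq V$ if $V_1$ arises by zero or more such replacements. Then $V_1$ has the same $x$-coordinates and $y$-coordinates as $V$, and has at most as many points as $V$ in each quadrant $\{x\ge b,\ y\ge c\}$.

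**(S3)** Let $Z_{V,W}(s)$ be the Rankin–Selberg integral on $S(V)\times S(-W)$, and put
$$L_{V,W}(s)=\prod_{v,w}\Gamma_{\mathbb C}\big(s+\max(x_v-x_w,\ y_v-y_w)\big),$$
where the maximum is taken by real part. Then $Z_{V,W}(s)/L_{V,W}(s)$ is a nonzero continuous bilinear form for every $s$. It is holomorphic in $s$ and in the continuous inducing parameters.

Let $\ell_{V,W}\in\Phi(S(V),S(-W))$ be its value at $s=\frac12$.

The automorphisms $g\mapsto{}^tg^{-1}$ and $g\mapsto\bar g$ preserve $H$. The first negates all points, and the second exchanges the two coordinates. We use the resulting mirror images of our statements freely.

Let $V^v$ denote $V$ with $v$ replaced by $v+(1,0)$. The Borel-stable flag in $E$ filters $S(V)\otimes E$, and $Y$ acts on the $i$-th graded piece by $x_{v_i}$. Choose the order in (S1) so that the points on the line $x=a$ appear from high to low. Then:

> $F_aS(V)$ is filtered by the modules $S(V^v)$ with $x_v=a$. For the highest such $v$, the module $S(V^v)$ is a submodule, and it contains the image of $P_a(Y)$.

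**Lemma 2.** $\Phi(S(V),S(-W))=\mathbb C\,\ell_{V,W}$.

*Proof.* We follow the scheme of [MW], with the switching argument of [CS]. When $|V|-|W|=\pm1$, let $\phi(V,W)$ be the dimension of the space of pairings of $S(V)$ with $S(-W)$ invariant under the smaller group. It is symmetric in $V$ and $W$.

Let $M,N$ be principal series of $GL_{m+1},GL_m$, and put $I=\chi_p\times N\times\chi_{p'}$. This is a space of sections over the variety of incident (line, hyperplane) pairs in $\mathbb C^{m+2}$. Let $\Delta,\Delta'$ be the last homogeneous coordinates of the line and the hyperplane. The set $\Delta\Delta'\ne0$ is a $GL_{m+1}$-orbit with stabilizer $GL_m$. Restriction to this orbit and Frobenius reciprocity give a map $\rho:\Phi(I,M)\to\Phi(M,N)$. It has two properties.

(α) *Any given finite-dimensional subspace lies in the image of $\rho$ when $p=(s,s)$, $p'=(-s',-s')$ and $s,s'\gg0$.* Indeed, by moderate growth the integral over the open orbit then converges absolutely on all of $I$.

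(β) *Write $M=S(-W)$. If no $x_w-x_p$ and no $x_{p'}-x_w$ lies in $\frac12+\mathbb Z_{\ge0}$, then $\rho$ is injective.* A form $\ell\in\ker\rho$ has finite order and is supported on $\Delta\Delta'=0$, so $\ell\circ\Delta^k\Delta'^k=0$ for some $k$. But $\ell\circ\Delta$ is the restriction of $T\ell$ to the submodule $\chi_{p+(1,0)}\times N\times\chi_{p'}$ of $I\otimes E$. This submodule contains the image of $P_{x_p}(Y)$. By Lemma 1(1), each successive composition with $\Delta$ is injective. The same holds for $\Delta'$ by symmetry, so $\ell=0$.

Now suppose $\phi(V,W)\ge2$. Let $p$ be a rightmost point of a class with more than one element. By (α) we can add two points, each alone in its class, to the smaller multiset while keeping $\phi\ge2$. After doing this once or twice, the larger multiset contains both $p$ and a new point $p'$. By (S1) and (β) we can delete $p$ and $p'$, still keeping $\phi\ge2$.

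Repeating this, we reach a pair in which every point is alone in its class. Both standard modules are then irreducible, contradicting [SZ]. ∎

Consequently $\mathrm{Hom}_H(L(V),L(W))\neq0$ if and only if $\ell_{V,W}$ kills both $\operatorname{rad}S(V)$ and $\operatorname{rad}S(-W)$.

We say that a form *induces a nonzero form* on a subquotient $M_0/M_1$ if it kills $M_1$ but not $M_0$.

**Lemma 3 (moving one point).** *Put $\ell=\ell_{V,W}$.*

- *(a) Let $v$ be the highest point of $V$ on $x=a$. If no $w>v$ lies on $x=a+\frac12$, then $T\ell$ is nonzero on the submodule $S(V^v)$.*
- *(b) Suppose $V$ has exactly two points on $x=a$ and $W$ has exactly one on $x=a+\frac12$. Then for one of the two points $v$, the form $T\ell$ induces a nonzero form on the subquotient $S(V^v)$.*
- *(c) Suppose $v$ is the only point of $V$ on $x=a$, and some $w>v$ lies on $x=a+\frac12$. Then $T\ell$ vanishes on $F_aS(V)$.*

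*The same statements hold with $V$ and $W$ interchanged, using the mirror image of $T'$ on $S(-W)\otimes E'^*$.*

*Proof.* Part (b) follows from Lemma 1 and the filtration above.

For (a) and (c), let $\omega$ be the Whittaker functional of $S(V)$, with character $\psi$. Then $\omega\otimes e^*$ is a Whittaker functional on $S(V)\otimes E$.

Consider any Whittaker functional $\sum_{j\ge k}\omega_j\otimes e_j^*$ with $k>1$ and $\omega_k\neq0$. For $i<k\le j$ it satisfies $\omega_j(E_{ij}m)=d\psi(E_{ij})\omega_j(m)$. Composing it with $Y$ therefore gives a functional of the same shape, with leading term $d\psi(E_{k-1,k})\,\omega_k\otimes e^*_{k-1}\ne0$. Since $\deg P_a=n$, it follows that $(\omega\otimes e^*)\circ P_a(Y)\ne0$.

So $\omega\otimes e^*$ restricts to a nonzero multiple of the Whittaker functional of $S(V^v)$. On $H$, the Whittaker function of $m\otimes\xi$ is $e^*(\xi)$ times that of $m$. Hence
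$$T\ell\big|_{S(V^v)}=c\,\frac{L_{V^v,W}}{L_{V,W}}\Big(\frac12\Big)\ \ell_{V^v,W},\qquad c\neq0 .$$
Up to a constant, the ratio of $L$-factors is $\prod(s+x_v-x_w)$, taken over those $w$ with $(x_v-x_w)-(y_v-y_w)\ge0$. It vanishes at $\frac12$ exactly when some $w>v$ has $x_w=a+\frac12$. This proves (a) and (c).

For $T'$, the Whittaker function of $E_{i,n+1}m$ on $H$ is $d\psi(E_{n,n+1})\,h_{ni}$ times that of $m$. So $T'$ turns the Rankin–Selberg integral into the one formed with the functional $\omega'\otimes e_n^*$ on $S(-W)\otimes E'$, where $\omega'$ is the Whittaker functional of $S(-W)$. The same argument applies. Negating all points gives the stated version. ∎

Call $(V,W)$ *spread* if, within each class, distinct points have $x$-coordinates at least $10$ apart and $y$-coordinates at least $10$ apart.

**Lemma 4.** *It suffices to prove Theorem A for spread pairs.*

*Proof.* Suppose $V$ has no point on $x=a+1$ and $W$ has none on $x=a+\frac12$. Let $v$ be the lowest point of $V$ on $x=a$, and put $V'=V^v$. The poset is unchanged.

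Let $F^-$ be the translation functor that lowers $a+1$ to $a$. Then $F^-S(V')=S(V)$. This is translation within a facet or to its boundary, so it takes irreducible modules to irreducible modules or zero [V, Ch. 7].

Some $V_1\preceq V'$ therefore has $F^-L(V_1)=L(V)$. This module is a quotient of the standard module $F^-S(V_1)$, so $V_1=V^u$ for a point $u$ on $x=a$. The quadrant inequalities in (S2) force $V_1=V'$. Thus $F^-\operatorname{rad}S(V')=\operatorname{rad}S(V)$.

By Lemma 1, the natural map $\Phi(M,N)\to\Phi(F^-M,N)$ is injective for all submodules $M\subset S(V')$ and $N\subset S(-W)$. By Lemma 2 it takes $\ell_{V',W}$ to a nonzero multiple of $\ell_{V,W}$. So one of these forms kills both radicals if and only if the other does.

The same holds for moves of $W$-points and for vertical moves. Working from the right, and then from the top, such moves make any pair spread. ∎

## 4. Matching numbers of an invariant form

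Let $\Sigma(V|W)$ be the set of all $V'$ such that, for some $k$, the module $L(V')$ is a composition factor of
$$(S(V)\otimes E^{\otimes k})\big/(\text{left kernel of }T^k\ell_{V,W}).$$
Define $\Sigma(W|V)$ in the same way, using the mirror image of $T'$ and composition factors $L(-W')$ in the second variable. Lemmas 5 and 6 also hold with $V,W$ interchanged, with the same proofs.

Any $V'$ reached from $V$ by moves of types (a) and (b) lies in $\Sigma(V|W)$. Indeed, by Lemma 2 and naturality, $T^k\ell_{V,W}$ induces a nonzero form on a subquotient $S(V')$.

For a region $R$, consider matchings made of disjoint pairs $v<w$, with $v\in V_R$ and $w\in W_R$. Let $\kappa_R(V,W)$ be the number of points of $V_R$ missed by a maximum matching. Define $\kappa_R(W,V)$ by interchanging the roles, using pairs $w<v$.

**Lemma 5.** *Let $(V,W)$ be spread, and let $R=\{a\le x<b,\ y\ge c\}$. Take $b$ in the lattice of $V$, at distance at least $2$ from all $x$-coordinates. Then some $V'\in\Sigma(V|W)$ is obtained by moving points of $V_R$ to the right, none beyond $x=b$, and at least $\kappa_R(V,W)$ of them onto $x=b$.*

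*Proof.* Sweep from left to right, carrying along the points of $V_R$ met so far. These are higher than any other $V$-point on their line. By move (a) they can be moved to the next line, highest first, unless some $w\in W_R$ lies between the two lines.

In front of such a $w$, hold the carried points on $x=x_w-\frac32$. Feed them one at a time to $x=x_w-\frac12$. Whenever two are there, move (b) takes one across. If the last remaining point is higher than $w$, move (a) takes it across too. Otherwise leave it behind and match it with $w$.

The points left behind belong to a matching in $R$. All the others reach $x=b$. ∎

For $\mathbf k\in\mathbb Z_{\ge0}^V$, let $V^{\mathbf k}$ be obtained by moving each $v$ to the right by $k_v$.

**Lemma 6.** *Fix a matching of pairs $v<w(v)$. Every $V'\in\Sigma(V|W)$ satisfies $V'\preceq V^{\mathbf k}$ for some $\mathbf k$ with $x_v+k_v<x_{w(v)}$ for all matched $v$.*

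*Proof.* Call such $\mathbf k$ *allowed*. Deform each point $u$ to $u+(c_ut,c_ut)$, where the constants $c_u$ agree on matched pairs and are otherwise distinct. For small $t\ne0$, every class is a single point or a matched pair. Hence $S(V_t)\otimes E^{\otimes k}$ is a direct sum of modules $S(V_t^{\mathbf k})$. By Lemmas 2 and 3(c), $T^k\ell_{V_t,W_t}$ kills the sum $B_t$ of the summands that are not allowed.

Realize all these modules on one space of $K$-finite vectors, where $K=U(n+1)$. Choose a sequence $t\to0$ along which $B_t$ converges in the Grassmannian of every $K$-isotypic component. The limit $B_0$ is a submodule of $S(V)\otimes E^{\otimes k}$. By (S3), it is killed by $T^k\ell_{V,W}$.

On each isotypic component of the quotient by $B_t$, the traces of $K$-invariant elements of the enveloping algebra converge along this sequence. Such traces determine composition factors. So the quotient by $B_0$ has the composition factors of a sum of modules $S(V^{\mathbf k})$ with $\mathbf k$ allowed. Now apply (S2). ∎

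**Proposition 7.** *Let $(V,W)$ be spread. Suppose $\ell_{V,W}$ induces a nonzero form on a subquotient $L(V_1)$ of $S(V)$. Suppose $V$ and $V_1$ agree on $\{x\ge b\}$, and let $R$ be a region of one of the forms*
$$\{a\le x<b,\ y\ge c\}\qquad\text{or}\qquad\{x<b,\ c\le y\le c'\}.$$
*Then*
$$\kappa_R(V_1,W)\le\kappa_R(V,W),\qquad\kappa_R(W,V_1)\le\kappa_R(W,V).\tag{2}$$

*Proof.* The induced form pulls back to a nonzero multiple of $\ell_{V_1,W}$. By naturality,
$$\Sigma(V_1|W)\subset\Sigma(V|W),\qquad \Sigma(W|V_1)\subset\Sigma(W|V).$$

Let $R$ be of the first form. We may adjust $b$ as in Lemma 5 without changing which points lie on each side of it. Let $r(\cdot)$ count points in $\{x\ge b,\ y\ge c\}$. Lemma 5 gives $V'\in\Sigma(V_1|W)$ with
$$r(V')\ge r(V_1)+\kappa_R(V_1,W).$$

Apply Lemma 6 to a maximum matching for $(V,W)$ in $R$, obtaining $V'\preceq V^{\mathbf k}$. Comparing $x$-coordinates shows that $\mathbf k$ moves only points with $a\le x<b$. The matched points stay to the left of $b$. Therefore
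$$r(V_1)+\kappa_R(V_1,W)\le r(V^{\mathbf k})\le r(V)+\kappa_R(V,W).\tag{3}$$
The same argument for $W$ gives $\kappa_R(W,V_1)\le\kappa_R(W,V)$. So far we have not used the agreement of $V$ and $V_1$. It gives $r(V_1)=r(V)$, and hence (2).

For $R$ of the second form, apply these two inequalities after the reflection $(x,y)\mapsto(-y,-x)$. The multisets $V$ and $V_1$ have the same heights in $\{x<b\}$. So the terms $r$ again cancel, and $|V_R|=|V_{1,R}|$. The inequalities then say that maximum matchings of both kinds, $w<v$ and $v<w$, are at least as large for $V_1$ as for $V$. This is (2). ∎

## 5. Theorem A: necessity

Let $(V,W)$ be spread, and suppose $\ell_{V,W}$ kills $\operatorname{rad}S(V)$. We prove the right inequality in (1). The left one follows by interchanging $V$ and $W$.

Let $C$ be convex and contained in one class, with $V_C\neq\emptyset$. Let $A$ be the set of points outside $C$ that are greater than some point of $C$. Let $B$ be the set of all remaining points. Both $A$ and $A\cup C$ are upward closed, so
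$$S(V)=S(V_A)\times S(V_C)\times S(V_B).$$
Our form kills the proper submodule
$$N_C=S(V_A)\times\operatorname{rad}S(V_C)\times S(V_B).$$

**Step 1: isolate $C$ in a vertical strip.** Move the points of $A$ far to the right, rightmost first. A point of $A$ passes only points lower than itself, so every step is a move of type (a).

After each step, the new form still kills the corresponding submodule $N_C$. For a $W$-point this is naturality in the first variable. For a $V$-point $v$, the embedding $S(V^v)\subset S(V)\otimes E$ is induced from $S(V_A^v)\subset S(V_A)\otimes\mathbb C^{|V_A|}$. It therefore carries the new $N_C$ into $N_C\otimes E$.

In the same way, move the points of $B$ in our class far to the left. We obtain a spread pair in which some strip $\{a\le x<b\}$ contains exactly $C$, with $b$ as in Lemma 5.

**Step 2: count.** Put $h=|V_C|-|W_C|$. Apply Lemma 5 with $c$ below all points. It gives $V'$ with at least $h$ points on $x=b$, obtained by moving only points of $V_C$. The module $L(V')$ is a composition factor of $(S(V)/N_C)\otimes E^{\otimes k}$.

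By Dilworth's theorem, $V_C$ is a disjoint union of $d=\mathrm{wd}(V_C)$ chains $c_1,\dots,c_d$. By (S1), $L(V')$ is a composition factor of
$$\big(S(V_A)\times L(c_1)\times\dots\times L(c_d)\times S(V_B)\big)\otimes E^{\otimes k}.$$

Every infinitesimal character occurring here is obtained by raising entries. Entries belonging to one $c_i$ stay distinct, because finite-dimensional modules have regular infinitesimal character. To obtain the infinitesimal character of $L(V')$, only entries of $V_C$ can be raised. So $b$ occurs in it at most $d$ times. Hence $h\le d$. ∎

## 6. Theorem A: sufficiency

Let $(V,W)$ be spread and satisfy (1). By symmetry it suffices to show that $\ell_{V,W}$ kills $\operatorname{rad}S(V)$. Suppose it does not. Then it induces a nonzero form on a subquotient $L(V_1)$ with $V_1\ne V$. Work in a class where $V_1$ and $V$ differ.

### Generic matrices

Let $g$ be a $V\times W$ matrix with independent indeterminates in the positions $v<w$ and zeros elsewhere. Let $f$ be a $W\times V$ matrix with further indeterminates in the positions $w<v$. Write $g_R,f_R$ for the submatrices belonging to a rectangle $R$, possibly unbounded. Then
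$$\kappa_R(V,W)=|V_R|-\operatorname{rk}g_R,\qquad\kappa_R(W,V)=|W_R|-\operatorname{rk}f_R.$$

Any square matrix supported on the pairs $u<u'$ of a poset has corank at least the width. Indeed, a nonzero minor of size $j$ yields a partition of the $m$ elements into $m-j$ chains.

We claim that (1) implies
$$\operatorname{corank}(g_Rf_R)=\mathrm{wd}(V_R),\qquad\operatorname{corank}(f_Rg_R)=\mathrm{wd}(W_R).\tag{4}$$

By specialization, $\operatorname{rk}(g_Rf_R)$ is at least the maximum number of disjoint paths $v<w<v'$ in the graph with three layers $V_R,W_R,V_R$. By Menger's theorem this is the minimum size of a cut.

Given a cut, let $D$ be the set of points of $V_R$ that it removes from neither outer layer. Let $C$ be the convex hull of $D$ in the poset. The cut contains $W_C$, so its size is at least
$$|V_R|-|V_C|+|W_C|\ \ge\ |V_R|-\mathrm{wd}(V_R).$$
This proves the first equality in (4), and the second is symmetric.

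### Choice of a rectangle

Let $z$ be the rightmost point of $V_1\setminus V$, and take $b$ just to the right of $z$. Then $V$ and $V_1$ agree on $\{x\ge b\}$. Let $q\in V$ be the point with $y_q=y_z$. We have $x_q<x_z$.

Consider the following sequence of regions.

- Start with $\{x<b,\ y=y_q\}$.
- Raise the top edge, gaining one point of $V\sqcup W$ at a time, until the region is $\{x<b,\ y\ge y_q\}$.
- Move the left edge to the right, losing one point at a time, until $q$ has just been lost.

Every region in the sequence contains $z$ and is of a type allowed in Proposition 7.

Call a region *dependent* if it contains $q$, and row $q$ of its matrix $g$ is a linear combination of the other rows. The first region is dependent and the last is not. Choose consecutive regions $R^-,R^+$ such that $R^-$ is dependent and $R^+$ is not.

Adding a row or deleting a column preserves dependence. So $R^+$ arises from $R^-$ in one of two ways:

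- by adding a top point $w_0\in W$; or
- by deleting a leftmost point $q'\in V$.

Put $R=R^+\cap\{y>y_q\}$. Since $R^+$ is not dependent, $\kappa_{R^+}(V,W)=\kappa_R(V,W)$. On the other hand, $z$ is the rightmost point of $V_1\sqcup W$ in $R^+$, so it cannot be matched. Hence $\kappa_{R^+}(V_1,W)=\kappa_R(V_1,W)+1$.

Apply the first inequality of (2) to $R^+$ and the second to $R$. We obtain
$$\kappa_R(V_1,W)+\kappa_R(W,V_1)<\kappa_R(V,W)+\kappa_R(W,V).\tag{5}$$

### The key inclusion

**Claim.** $\ker f_R\subset\operatorname{im}g_R$.

Suppose not. Then there are a column vector $k$ and a row vector $\eta$ with $f_Rk=0$, $\eta g_R=0$ and $\eta k\neq0$. Choose $v\in V_R$ with $\eta_vk_v\ne0$. Since $R^-$ is dependent, there is also a row vector $\xi$ with $\xi g_{R^-}=0$ and $\xi_q\ne0$.

Extend $k$ by zero to $V_{R^-}$, and put $X=g_{R^-}f_{R^-}$. Since $W_{R^-}\subset W_R$, we have $Xk=0$. Also $\xi X=0$. If some $u$ in the support of $\xi$ satisfied $u<v$, then $X+E_{uv}$ would have larger rank than $X$, contradicting (4). Thus:

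> No point in the support of $\xi$ is less than $v$.

Write $\xi=\xi'+\xi''$, where $\xi'$ is supported on $\{x\ge x_v\}$ and $\xi''$ on $\{x<x_v\}$. Every point in the support of $\xi''$ is higher than $v$. Since $q$ is lower than $v$, we get $\xi'_q\ne0$. Moreover $\xi'$ is supported in $R^+$, because a deleted point $q'$ lies to the left of $v$.

Suppose $\xi'g_{R^+}$ has a nonzero entry at $w$. Then $x_w>x_v$. If $w=w_0$, then $w$ is higher than $v$. Otherwise $w\in R^-$, so $\xi''g_{R^-}$ also has a nonzero entry at $w$, and again $w$ is higher than $v$. Therefore $\xi'g_{R^+}$ is supported on $\{w:w>v\}$.

Since $\eta_v\neq0$, row $v$ of $g_R$ lies in the span of the other rows. Its entries in the positions $w>v$ are indeterminates that occur in no other row. So this span contains every vector supported on $\{w:w>v\}$. In particular it contains $\xi'g_{R^+}$.

As $\xi'_q\ne0$, the region $R^+$ is dependent. This contradiction proves the claim.

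### Conclusion

By the claim, $\operatorname{rk}(f_Rg_R)=\operatorname{rk}f_R+\operatorname{rk}g_R-|V_R|$. Together with (4), this gives
$$\mathrm{wd}(W_R)=\kappa_R(V,W)+\kappa_R(W,V).$$
Let $f_1,g_1$ be the generic matrices for $(V_1,W)$ on $R$. Sylvester's rank inequality gives
$$\mathrm{wd}(W_R)\le\operatorname{corank}(f_1g_1)\le\kappa_R(V_1,W)+\kappa_R(W,V_1).$$
These two relations contradict (5). Theorem A is proved. ∎

## 7. Proof of Theorem B

### Known facts

Let $\pi,\sigma$ be representations of $U(p,q)$ and $U(p',q')$, with $|(p-q)-(p'-q')|=1$. Let $m(\pi,\sigma)$ be the dimension of the space of Bessel functionals on $\pi\otimes\sigma^\vee$. It equals $\dim\mathrm{Hom}(\pi,\sigma)$ when the first group has one more variable than the second. It is symmetric on irreducible representations.

We use the following results. For (U1) and (U2) see [C, Theorems A and B], and for (U3) see [He, X].

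**(U1)** The number $m$ is unchanged if either representation is parabolically induced together with unitary characters of $\mathbb C^\times$ in general position.

**(U2)** For irreducible $\tau,\sigma$ and a character $\chi$ of $\mathbb C^\times$, we have $m(\chi\rtimes\tau,\sigma)\ge m(\tau,\sigma)$. Equality holds if the real exponent of $\chi$ is at least every Langlands exponent of $\sigma$. Two standard modules have the same multiplicity as their tempered data $\pi_0,\sigma_0$.

**(U3)** Let $\pi_0,\sigma_0$ be discrete series. List the entries of their Harish-Chandra parameters together in decreasing order. Record the sign of each entry of $\pi_0$, and the opposite of the sign of each entry of $\sigma_0$. Then $m(\pi_0,\sigma_0)\neq0$ if and only if this word alternates.

Induction in general position preserves irreducibility and commutes with $F_a$ for $a\in\frac12\mathbb Z$. By (U1) we may therefore arrange that either chosen group has exactly one more variable than the other. We suppress the added characters.

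We also use standard facts about cohomological induction in the good range [VZ, §6; KV, Chs. VII, VIII, XI]. Put $\chi_{b,a}(z)=z^b\bar z^{-a}$.

**(A1)** A block $(I;p_I,q_I)$ with $I=[a,b]$ contributes the characters $\chi_{b-j,a+j}$, $0\le j<\min(p_I,q_I)$, to the Langlands data. Its middle $|p_I-q_I|$ entries go to the discrete series $\pi_0$, with the sign of $p_I-q_I$.

For a noncompact block $I$, let $\pi'$ be obtained by *trimming* $I$: delete $a$ and $b$, and lower its signature by $(1,1)$. If $I$ is a longest noncompact block, then $\pi$ is a quotient of $\chi_{b,a}\rtimes\pi'$ and a submodule of $\chi_{a,b}\rtimes\pi'$.

**(A2)** For any noncompact block $I$, the composition factors of these two induced modules are cohomologically induced like $\pi$, with the character of $U(p_I,q_I)$ replaced by irreducible modules having the same infinitesimal character. Cohomological induction preserves irreducibility, concatenates Langlands data, and commutes with $F_c$ when $c,c+1\in I$.

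Call two entries $\{a,a+1\}$ of a regular infinitesimal character a *link* of an irreducible $\pi$ if $F_a\pi=0$. This means that the corresponding root lies in the $\tau$-invariant.

**(A3)** Merge adjacent compact blocks of the same sign, and call the resulting blocks *maximal*. The links of a cohomological representation are exactly the consecutive pairs within its maximal blocks.

### Links

Part (1) of the next lemma is a case of the vanishing theorem of [KS].

**Lemma 8.** *Let $\pi,\sigma$ be irreducible with regular infinitesimal characters, and suppose $m(\pi,\sigma)\neq0$.*

1. *If $\{a,a+1\}$ is a link of $\pi$, then $a+\frac12$ is an entry of $\sigma$.*
2. *If $\{a+1,a+2\}$ is also a link of $\pi$, then $\{a+\frac12,a+\frac32\}$ is a link of $\sigma$.*

*Proof.* Put $\pi$ on the larger group. Part (1) follows from Lemma 1(1), and does not need $\sigma$ to be regular.

For (2), suppose that $\bar\sigma=F_{a+1/2}\sigma$ is nonzero. It is irreducible and has no entry $a+\frac12$. By (1), $\Phi(\pi,\bar\sigma^\vee)=0$. Lemma 1(3) now gives
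$$\Phi(\pi,F_{-a-3/2}\,\bar\sigma^\vee)\cong\Phi(F_{a+1}\pi,\bar\sigma^\vee)=0.$$
By adjunction, $\sigma^\vee$ is a quotient of $F_{-a-3/2}\,\bar\sigma^\vee$. This contradicts $m(\pi,\sigma)\ne0$. ∎

### Reformulation

Call cohomological $\pi,\sigma$ *paired* if they have presentations in which the sets $I_i\cup J_i$ are intervals of $\frac12\mathbb Z$ and $|I_i|-|J_i|=\pm1$. Order these intervals decreasingly, and put
$$d_i=(p_i-q_i)-(p_i'-q_i').$$

By (A1), the part of the word in (U3) contributed by $I_i\cup J_i$ has odd length. It alternates exactly when $d_i=\pm1$, and it then begins and ends with $d_i$. So the whole word alternates exactly when the $d_i$ are alternately $1$ and $-1$. In Theorem B we have $\sum d_i=1$, and this is condition (2) of that theorem.

It therefore suffices to prove:

> $m(\pi,\sigma)\neq0$ if and only if $\pi,\sigma$ are paired and the word of $(\pi_0,\sigma_0)$ alternates.

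### Necessity

Suppose $m(\pi,\sigma)\ne0$. The word alternates by (U2) and (U3).

Let $I=[a,b]$ be a noncompact block of $\pi$. By Lemma 8, some maximal block $J$ of $\sigma$ contains $[a+\frac12,b-\frac12]$. Applying Lemma 8(2) with the roles reversed, and using the maximality of $I$, gives $J\subset[a-\frac12,b+\frac12]$. So $J$ is concentric with $I$, unless $J=I\pm\frac12$.

Suppose $J=I+\frac12$; the other case is symmetric. By (A1) and (U2), trimming a longest noncompact block among those of $\pi$ and $\sigma$ preserves $m\ne0$. Do this repeatedly until $I$ or $J$ is trimmed for the first time.

- If $I$ is trimmed, the entry $b$ disappears while $\{b-\frac12,b+\frac12\}$ remains a link.
- If $J$ is trimmed, the entry $a+\frac12$ disappears while $\{a,a+1\}$ remains a link.

Both cases contradict Lemma 8(1).

Thus every noncompact block of either representation has a concentric partner whose length differs by one. Split all remaining blocks into singletons and pair them with empty blocks. This shows that $\pi,\sigma$ are paired.

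### Sufficiency

We use induction on the sum of $\min(p_I,q_I)$ over the blocks of both representations. If this sum is zero, apply (U3).

Otherwise choose a longest noncompact block $I=[a,b]$, say of $\pi$. Its partner is $J=[a+\frac12,b-\frac12]$, because a longer partner would also be noncompact. Let $\pi'$ be obtained by trimming $I$.

**Case 1: $J$ is compact.** Say $J$ has signature $(k,0)$, so that $I$ has signature $(k,1)$. The opposite sign is symmetric.

The pair $(\pi',\sigma)$ satisfies the hypothesis, so $m(\pi',\sigma)\neq0$ by induction. By (U2), $m(\pi_1,\sigma)\ne0$ for some composition factor $\pi_1$ of $\chi_{b,a}\rtimes\pi'$. By (A2), the Langlands data of $\pi_1$ and $\pi$ agree outside $I$.

The word for $(\pi_1,\sigma)$ must alternate. So the $k-1$ interior entries of $I$ belong to the discrete series datum of $\pi_1$, with sign $+$. If $a$ and $b$ also belonged to it, one of them would have sign $-$, and the word would not alternate. Hence they form the character $\chi_{b,a}$, and $\pi_1=\pi$.

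**Case 2: $J$ is noncompact.** Let $\sigma'$ be obtained by trimming $J$. The pair $(\pi',\sigma')$ satisfies the hypothesis. Put $\pi$ on the group $G$ in $n+1$ variables and $\sigma$ on $H$. By induction there is a nonzero equivariant map $\theta:\pi'\to\sigma'$.

Take the parabolic subgroups of $G$ and $H$ that stabilize the same isotropic line. Their modulus characters are $|z\bar z|^n$ and $|z\bar z|^{n-1}$. So $\varphi\mapsto\theta\circ\varphi|_H$ is an $H$-map
$$\chi_{a,b}\rtimes\pi'\longrightarrow\chi_{a+1/2,\,b-1/2}\rtimes\sigma'.$$
It is nonzero on the submodule $\pi$, because evaluation at the identity maps $\pi$ onto a dense subspace of $\pi'$.

Let $\sigma_1$ be an irreducible quotient of the closure of the image of $\pi$. Then $m(\pi,\sigma_1)\ne0$. By Lemma 8(2), all consecutive pairs in $J$ are links of $\sigma_1$.

By (A2), $\sigma_1$ is cohomologically induced from a module whose factor at $J$ has every simple root in its $\tau$-invariant. That factor is therefore finite-dimensional. Its infinitesimal character is $J$, so it is the character that defines $\sigma$. Hence $\sigma_1=\sigma$.

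This completes the induction and proves Theorem B. ∎
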